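\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\mr}{\mathrm{mr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{The Approximability of Minimal Reachability and Sparse Linear Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a linear system with $n$ variables and a target state, we ask how few variables must be actuated to steer the system to the target. We show that approximating this number within a factor of $n^{1-\epsilon}$ is NP-hard for every $\epsilon>0$, even for stable symmetric systems. The previous lower bound was $2^{\log^{1-\delta}n}$, under a stronger complexity assumption. The proof gives the same $n^{1-\epsilon}$ bound for the sparsest real solution of a system of linear equations. The exponent is optimal, since a simple algorithm achieves a factor of $O(n/\log n)$.
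\end{abstract}

\section{Introduction}

This paper concerns large systems in which only a few variables can receive an input. Full controllability is often more than such a system needs: the task may be to move a power grid or a biochemical network to one particular operating point. It is natural to ask whether a small set of inputs for this narrower task can be found efficiently.

We thus consider a matrix $A\in\mathbb{Q}^{n\times n}$, a target $x^*\in\mathbb{Q}^n$, and, for a set $S\subset\{1,\ldots,n\}$, the system
\[
\dot x=Ax+\sum_{i\in S}{\bf e}_iu_i,\qquad x(0)=0,
\]
where ${\bf e}_i$ is the $i$'th basis vector. The states it can reach form the subspace
\[
{\cal R}(S)={\rm span}\{A^k{\bf e}_i ~|~ i\in S,\ k\geq0\}.
\]
The \emph{minimal reachability problem} \cite{TJP} asks for a smallest $S$ with $x^*\in{\cal R}(S)$. We write $\mr(A,x^*)$ for its size.

Our starting point is the work of Olshevsky \cite{O} on the problem of achieving ${\cal R}(S)=\R^n$. He observed that the Popov--Belevitch--Hautus (PBH) test turns it into a hitting set problem for the supports of the left eigenvectors, and that a hard instance can be planted by prescribing some eigenvectors and completing them to a basis. He proved in this way that its approximability is $\Theta(\log n)$. Jadbabaie, Olshevsky, Pappas and Tzoumas \cite{JOPT} later showed that reaching one target is harder: it cannot be approximated within $2^{\log^{1-\delta}n}$ unless NP has randomized quasi-polynomial time algorithms. This is still the bound reported in the recent survey \cite{survey}. It is $n^{o(1)}$, and so it leaves room for an algorithm with a factor such as $n^{0.01}$.

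The bound in \cite{JOPT} is inherited from an older problem, that of finding the sparsest solution of $Ux=d$ \cite{GJ,Nat}. Hardness within $2^{\log^{1-\delta}n}$ for that problem goes back to \cite{ABSS,AK}, and was extended to approximate solutions in \cite{FKT}. All the lower bounds that we know over the reals, including those for the homogeneous version \cite{BGLR}, are $n^{o(1)}$. Polynomial-factor hardness has been announced for the binary nearest codeword and closest lattice vector problems \cite{OAI}, by an argument in characteristic two which does not appear to extend to real unknowns.

Our first result determines the exponent for minimal reachability.

\begin{theorem}\label{th:reach}
For every $\epsilon\in(0,1/2)$, it is NP-hard to distinguish $\mr(A,x^*)\leq n^{\epsilon}$ from $\mr(A,x^*)>n^{1-\epsilon}$. This remains so when $A$ is symmetric and its only eigenvalues are $-1$ and $-2$.
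\end{theorem}

Thus, unless $P=NP$, no polynomial-time algorithm has approximation factor $n^{1-\epsilon}$ for any $\epsilon>0$. We obtain this by applying the eigenvector construction of \cite{O} to the linear equations supplied by our second result, whose proof takes up most of the paper.

\begin{theorem}\label{th:sparse}
For every $\epsilon\in(0,1/2)$, there is a deterministic polynomial-time algorithm which turns a 3-CNF formula into a system $Ux=d$ in $n$ unknowns, with coefficients in $\{0,1,-1\}$, such that:
\begin{enumerate}
\item[(i)] if the formula is satisfiable, the system has a solution in $\{0,1\}^n$ with at most $n^\epsilon$ nonzero entries;
\item[(ii)] if it is not, every solution over $\R$, or over any other field, has more than $n^{1-\epsilon}$ nonzero entries.
\end{enumerate}
\end{theorem}

These bounds leave little room for algorithms, and a standard partitioning argument nearly meets them.

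\begin{theorem}\label{th:alg}
For $n\geq 2$, minimal reachability can be approximated within a factor of $\lceil n/\log n\rceil$ in polynomial time.
\end{theorem}

The proof of Theorem \ref{th:sparse} does not use the PCP theorem, but it borrows several ideas. Writing local consistency as linear equations comes from \cite{ABSS}. Comparing axis-parallel planes of a three-dimensional array comes from the testing of tensor codes \cite{BS,Vid}, and applying such a test recursively comes from proof composition \cite{AS}. Removing one entry at a time is how expander codes are decoded \cite{SS}. Umans \cite{Um} used expander-like graphs to obtain polynomial inapproximability for other minimization problems. The one substantial result we quote is the expander construction of Guruswami, Umans and Vadhan \cite{GUV}.

The rest of the paper is organized as follows. Section \ref{sec:hard} proves Theorems \ref{th:reach} and \ref{th:sparse} and derives some corollaries. Section \ref{sec:alg} proves Theorem \ref{th:alg}, and Section \ref{sec:concl} lists some remaining questions. All logarithms are to base two.

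\section{Intractability results for minimal reachability}\label{sec:hard}

We begin with an informal overview. By the PBH test, $S$ must hit the support of every eigenvector that is not orthogonal to the target. If the eigenvalues are distinct, there are at most $n$ sets to hit, and the greedy algorithm loses only a logarithmic factor. We will instead place all the prescribed eigenvectors in a single eigenspace. Their linear combinations are then eigenvectors too, and hitting the resulting family of sets amounts to solving a linear system on the support $S$.

To build this linear system, imagine one unknown for each of the $2^N$ assignments of a formula. We will replace this enormous table of unknowns by polynomially many small tables, each recording a few parities of the assignment, and require the small tables to agree where they overlap. The difficulty is that tables which agree need not come from any global table, particularly since entries of opposite signs can cancel. We will choose the parities so that \emph{sparse} tables which agree always do. A final step then forces some table to be nearly full whenever the formula is unsatisfiable.

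\subsection{From linear equations to eigenvectors}

\begin{lemma}\label{pbh}
Let $A$ be symmetric. Then $x^*\in{\cal R}(S)$ if and only if $S$ meets the support of every eigenvector $v$ of $A$ with $v^Tx^*\neq0$.
\end{lemma}

\begin{proof}
The subspace ${\cal R}(S)^\perp$ is $A$-invariant, so it is spanned by eigenvectors. An eigenvector lies in it exactly when it vanishes on $S$. Finally, $x^*\in{\cal R}(S)$ exactly when $x^*$ is orthogonal to all these eigenvectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:reach}, assuming Theorem \ref{th:sparse}]
Take the system $Ux=d$ of Theorem \ref{th:sparse}. If Gaussian elimination shows that it has no real solution, replace it by $x_1=\cdots=x_n=1$, which preserves (ii). Discard redundant equations so that $U$ has full row rank, and set
\[
A=-I-U^T(UU^T)^{-1}U,\qquad x^*=U^T(UU^T)^{-1}d.
\]
These can be computed in polynomial time, and $A$ is symmetric. Its eigenvectors with eigenvalue $-1$ lie in $\ker U$ and are orthogonal to $x^*$. The other eigenvectors have eigenvalue $-2$ and are of the form $v=U^Ty$, for which $v^Tx^*=y^Td$.

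By Lemma \ref{pbh}, $x^*\in{\cal R}(S)$ if and only if every $y$ orthogonal to the columns of $U$ indexed by $S$ is orthogonal to $d$. This says that $d$ is in the span of those columns. Hence $\mr(A,x^*)$ equals the number of nonzero entries in the sparsest solution of $Ux=d$.
\end{proof}

\noindent{\bf Example:} Let $U$ have rows $(1,1,0)$ and $(0,1,1)$, and let $d=(1,1)^T$. Then
\[
A=-\frac13\begin{pmatrix}5&1&-1\\1&5&1\\-1&1&5\end{pmatrix},\qquad x^*=\frac13\begin{pmatrix}1\\2\\1\end{pmatrix}.
\]
The supports to be hit are $\{1,2\}$, $\{2,3\}$ and $\{1,2,3\}$, so $S=\{2\}$ suffices. The eigenvector $(1,0,-1)^T$ is missed, but it is orthogonal to $x^*$. Changing $d$ to $(1,-1)^T$ adds its support to the list, and then two inputs are needed.

\subsection{Tables and lossless families}

We now introduce the notation for the proof of Theorem \ref{th:sparse}. Fix a field $\F$; the reader may take $\F=\R$. A \emph{table} on a finite set $X$ is a function $\mu:X\to\F$. Its values are called \emph{weights}, and its \emph{mass} is their sum. Its \emph{atoms} are the points of nonzero weight, and $|\mu|$ is their number. The \emph{image} of $\mu$ under a map $\varphi$ is the table
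\[
(\varphi\mu)(y)=\sum_{x:\,\varphi(x)=y}\mu(x).
\]
It has the same mass as $\mu$, and $|\varphi\mu|\leq|\mu|$. The sets $X$ will be vector spaces over $\F_2$, and ``linear map'' means $\F_2$-linear unless we say otherwise.

\begin{definition}
A finite indexed family $\G$ of maps on $X$ is \emph{$(\kappa,\delta)$-lossless} if $\E_{g}|g(T)|\geq(1-\delta)|T|$ for every $T\subset X$ with $|T|\leq2^\kappa$. Here $g$ is uniform in $\G$.
\end{definition}

Say that $g$ \emph{isolates} an element of $T$ if no other element of $T$ has the same image. At least $2|g(T)|-|T|$ elements are isolated, and an isolated atom keeps its weight in the image table. So whenever $|\mu|\leq2^\kappa$,
\begin{equation}\label{iso}
\E_g|g\mu|\ \geq\ \E_g(\text{number of atoms isolated by }g)\ \geq\ (1-2\delta)|\mu|.
\end{equation}
Applying this to a difference of tables gives the following \emph{uniqueness property}. Two tables with at most $2^\kappa$ atoms in total are equal if they have the same images under a $(\kappa,1/4)$-lossless family.

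We will also use three immediate facts. Appending further outputs to the maps preserves losslessness. So does replacing each $g$ by $(x',x)\mapsto(x',gx)$. Composing independent members of two lossless families adds their parameters $\delta$.

\begin{lemma}[\cite{GUV}]\label{guv}
Let $M,\kappa,r$ be positive integers and $0<\delta<1$. There is a $(\kappa,\delta)$-lossless family of $q\leq(2M\kappa/\delta)^{r+1}$ linear maps on $\F_2^M$, each with at most $(1+1/r)\kappa+\log q$ output bits. It can be constructed in time polynomial in $q$.
\end{lemma}

\begin{proof}
Theorem 3.3 of \cite{GUV} states the following. Let $E$ be an irreducible polynomial of degree $M$ over $\F_q$, and let $h,m$ be positive integers. For $y\in\F_q$ and a polynomial $f$ of degree less than $M$, put
\[
g_y(f)=\big((f^{h^i}\bmod E)(y)\big)_{i=0,\ldots,m-1}.
\]
Then $\sum_y|g_y(T)|\geq\big(q-(M-1)(h-1)m\big)|T|$ whenever $|T|\leq h^m$.

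Let $a$ be the least integer with $2^a\geq M\kappa/\delta$. Take $h=2^{ra}$, $q=2^{(r+1)a}$ and $m=\lceil\kappa/(ra)\rceil$, and restrict to $f$ with coefficients in $\F_2$. Then $h^m\geq2^\kappa$, $Mhm/q\leq\delta$, and $m\log q\leq(1+1/r)\kappa+\log q$. The maps are linear because $h$ is a power of two, as noted in \cite{Che}. The polynomial $E$ can be found deterministically by \cite{Shoup}.
\end{proof}

\begin{lemma}\label{inter}
Let $\G$ be $(\kappa,\delta)$-lossless on $X$. Then the maps $(x_1,\ldots,x_w)\mapsto(gx_1,\ldots,gx_w)$, $g\in\G$, form a $(\kappa,w\delta)$-lossless family on $X^w$.
\end{lemma}

\begin{proof}
Let $T\subset X^w$ with $|T|\leq2^\kappa$. For each prefix $p$ of length less than $w$, let $m_p(x)$ count the elements of $T$ that begin with $(p,x)$, and order $X$ by decreasing $m_p$. Given $g$, discard all elements beginning with $(p,x)$ whenever $gx=gx'$ for some $x'$ earlier in this order. The elements that are never discarded have distinct images, as one sees from the first component in which two of them differ.

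The sets $T_{p,j}=\{x~|~m_p(x)\geq j\}$, $j\geq1$, are initial segments of the order. Hence the number of elements discarded at $p$ is $\sum_j(|T_{p,j}|-|g(T_{p,j})|)$. Its expectation is at most $\delta\sum_j|T_{p,j}|$, which is $\delta$ times the number of elements with prefix $p$. Summing over all prefixes gives $w\delta|T|$.
\end{proof}

\subsection{Recovering a table from its pieces}

The next two lemmas show that certain collections of sparse tables, if they agree on overlaps, are the images of one sparse table. The first will let us reduce the dimension by a constant factor.

\begin{lemma}\label{product}
Let $\G$ and ${\cal H}$ be $(\kappa,1/4)$-lossless families of at most $q$ maps each, from $X'$ to $Y'$ and from $X''$ to $Y''$ respectively. Let $\mu_h$, $h\in{\cal H}$, be tables on $X'\times Y''$, and let $\nu_g$, $g\in\G$, be tables on $Y'\times X''$. Suppose that each has at most $s$ atoms, that $qs\leq2^\kappa$, and that
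\[
(g\times{\rm id})\mu_h=({\rm id}\times h)\nu_g\qquad\text{for all }g,h.
\]
Then there is a table $\pi$ on $X'\times X''$ with $|\pi|\leq2s$ such that $\mu_h=({\rm id}\times h)\pi$ and $\nu_g=(g\times{\rm id})\pi$ for all $g,h$.
\end{lemma}

\begin{proof}
Let $T'$ be the set of first components of atoms of the $\mu_h$, and $T''$ the set of second components of atoms of the $\nu_g$. Both have at most $qs\leq 2^\kappa$ elements. Let $G$ be the matrix over $\F$ which sends a table on $T'$ to the list of its images under $\G$, and define $H$ likewise for $T''$ and ${\cal H}$. By Eq.~(\ref{iso}), both have full column rank.

Place the $\mu_h$ side by side in a matrix $P$ with rows indexed by $T'$. Stack the $\nu_g$ in a matrix $Q$ with columns indexed by $T''$. The hypothesis reads $GP=QH^T$. Choose $L$ with $LG=I$ and set $\pi=LQ$. Then $P=\pi H^T$. It follows that $QH^T=G\pi H^T$, and therefore $Q=G\pi$. These are the required identities. Finally, Eq.~(\ref{iso}) applied to each row of $\pi$ gives $|\pi|/2\leq\E_h|\mu_h|\leq s$.
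\end{proof}

Using this lemma alone would take about $\log N$ rounds and give a reduction of quasi-polynomial size. The second lemma lowers the dimension much faster. For a linear map $g$ on $\F_2^\ell$, let $g^{(i)}$ denote the map that applies $g$ to every line in direction $i$ of a three-dimensional binary array. Linear maps applied in different directions commute.

\begin{lemma}\label{cube}
Let $b\leq\ell$ and $\delta=1/(200\ell)$, and let $\G$ be a $(\kappa,\delta/\ell^2)$-lossless family of linear maps from $\F_2^\ell$ to $\F_2^b$, where $\kappa\geq1$. For $i=1,2,3$ and $g\in\G$, let $\mu^i_g$ be a table on the arrays with side $b$ in direction $i$ and side $\ell$ in the other two directions. Suppose that each has at most $s$ atoms, that $3s\leq2^\kappa$, and that
\begin{equation}\label{agree}
h^{(j)}\mu^i_g=g^{(i)}\mu^j_h\qquad\text{for all }i\neq j\text{ and }g,h\in\G.
\end{equation}
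Then there is a table $\pi$ on $\F_2^{\ell\times\ell\times\ell}$ with $|\pi|\leq2s$ such that $\mu^i_g=g^{(i)}\pi$ for all $i,g$.
\end{lemma}

\begin{proof}
We first prove the following claim.

\emph{Suppose tables with at most $2^\kappa$ atoms each satisfy Eq.~(\ref{agree}) and are not all zero. Then there are an array $a$ and a weight $\omega\neq0$ such that $\mu^1_f(f^{(1)}a)=\omega$ for at least three quarters of the $f\in\G$.}

By Lemma \ref{inter}, applying $\G$ in one direction is $(\kappa,\delta)$-lossless on all the arrays that occur. Applying independent members in two directions is $(\kappa,2\delta)$-lossless. Put $s_i=\E_g|\mu^i_g|$ and $\sigma=\max_is_i>0$. Eqs.~(\ref{iso}) and (\ref{agree}) give $s_j\geq(1-2\delta)s_i$ for all $i,j$, so every $s_i$ is at least $(1-2\delta)\sigma$.

For a triple $(f,g,h)\in\G^3$, the tables $\mu^1_f,\mu^2_g,\mu^3_h$ have a common image
\[
\nu=g^{(2)}h^{(3)}\mu^1_f=f^{(1)}h^{(3)}\mu^2_g=f^{(1)}g^{(2)}\mu^3_h
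\]
on $b\times b\times b$ arrays. Let $I_i$ be the set of such arrays which are the image of exactly one atom of the $i$'th table. Each $I_i$ consists of atoms of $\nu$. For a uniformly random triple we have $\E|\nu|\leq\sigma$ and $\E|I_i|\geq(1-4\delta)s_i\geq(1-6\delta)\sigma$. Therefore
\[
\E|I_1\cap I_2\cap I_3|\ \geq\ \sum_i\E|I_i|-2\,\E|\nu|\ \geq\ (1-18\delta)\sigma\ \geq\ (1-18\delta)s_3.
\]
The intersection has one element for each atom of $\mu^3_h$ whose image lies in it. By averaging, we can fix $h$ and an atom $\gamma$ of $\mu^3_h$ such that $f^{(1)}g^{(2)}\gamma\in I_1\cap I_2\cap I_3$ for all but an $18\delta$ fraction of the pairs $(f,g)$. Call these pairs \emph{good}, and let $\omega$ be the weight of $\gamma$.

For a good pair, let $\alpha$ and $\beta$ be the unique atoms of $\mu^1_f$ and $\mu^2_g$ whose image is $f^{(1)}g^{(2)}\gamma$. Both have weight $\omega$. The table $h^{(3)}\mu^1_f=f^{(1)}\mu^3_h$ has exactly one atom that $g^{(2)}$ sends to $f^{(1)}g^{(2)}\gamma$. This atom equals $h^{(3)}\alpha$, and it also equals $f^{(1)}\gamma$. Arguing in the same way for the other two pairs of tables, we get
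\begin{equation}\label{three}
h^{(3)}\alpha=f^{(1)}\gamma,\qquad h^{(3)}\beta=g^{(2)}\gamma,\qquad g^{(2)}\alpha=f^{(1)}\beta.
\end{equation}
If $(f,\tilde g)$ is also good, the first equality shows that $\tilde g^{(2)}h^{(3)}\alpha=f^{(1)}\tilde g^{(2)}\gamma$, so $\alpha$ is also the atom attached to $(f,\tilde g)$. Thus $\alpha=\alpha_f$ depends only on $f$. Likewise $\beta=\beta_g$ depends only on $g$.

By Markov's inequality, all but a $72\ell\delta<1/2$ fraction of the $g$ form a good pair with all but a $1/(4\ell)$ fraction of the $f$. These $g$ have no common kernel: losslessness for the set $\{0,u\}$ shows that a vector $u\neq0$ is annihilated by at most a $2\delta/\ell^2$ fraction of $\G$. So we can choose a set $\G_0$ of at most $\ell$ of them, together with linear maps $R_g$, such that $\sum_{g\in\G_0}R_g\,g$ is the identity on $\F_2^\ell$. Set
\[
a=\sum_{g\in\G_0}R_g^{(2)}\beta_g.
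\]
At least three quarters of the $f$ form a good pair with every member of $\G_0$. For these, the last equality in Eq.~(\ref{three}) gives
\[
f^{(1)}a=\sum_{g\in\G_0}R_g^{(2)}f^{(1)}\beta_g=\sum_{g\in\G_0}R_g^{(2)}g^{(2)}\alpha_f=\alpha_f.
\]
This proves the claim.

Now subtract $\omega$ from the weight of $g^{(i)}a$ in $\mu^i_g$, for every $i$ and $g$. This preserves Eq.~(\ref{agree}), adds at most one atom to each table, and lowers $s_1$ by at least $3/4-1/4=1/2$. Repeat as long as some table is nonzero. Since $s_1\leq s$ initially, there are at most $2s$ repetitions. The tables therefore never have more than $3s\leq2^\kappa$ atoms, and the claim continues to apply. The sum of the weighted arrays that were subtracted is the required $\pi$.
\end{proof}

\subsection{Networks of small width}

\begin{definition}
A \emph{network} is a finite multigraph with the following data. Each vertex $v$ has a binary vector space $X_v$. Each edge $e=uv$ has a binary vector space $Y_e$ and linear maps $\varphi_{e,u}:X_u\to Y_e$ and $\varphi_{e,v}:X_v\to Y_e$. There is also a list of \emph{tests}, each consisting of a vertex $v$, a linear map $\varphi$ on $X_v$, and a set of forbidden values of $\varphi$.

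A \emph{solution} assigns a table $\mu_v$ on $X_v$ to each vertex. The tables must all have the same mass, they must satisfy $\varphi_{e,u}\mu_u=\varphi_{e,v}\mu_v$ on every edge, and for every test $\varphi\mu_v$ must vanish on the forbidden values.
\end{definition}

A solution is \emph{$s$-sparse} if every table has at most $s$ atoms. It is a \emph{point solution} if every table has a single atom, of weight one. The \emph{size} of a network is its number of vertices, edges and tests, and its \emph{width} is the largest dimension of a space $X_v$ or $Y_e$.

We may always pad $X_v$ with extra coordinates that the maps ignore. A point solution extends by zeros. Conversely, projecting away the extra coordinates preserves solutions and their mass, and does not add atoms.

For the rest of this subsection, fix an integer $C\geq10$, let $N$ be sufficiently large in terms of $C$, and put
\[
\lambda=\lceil\log N\rceil,\qquad\kappa=2C\lambda.
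\]
All lossless families will be built from Lemma \ref{guv} with $r=1$, on spaces of dimension at most $8N$, and with $1/\delta\leq1600N$. Such a family has at most $N^5\leq2^{\kappa/4}$ members, and we may take its outputs to have exactly $3\kappa$ bits. Exponents written as $O(1)$ do not depend on $C$.

\begin{definition}
A \emph{model} of a binary space $X$ is a network without tests, together with linear maps $P_v:X\to X_v$, such that:
\begin{enumerate}
\item[(a)] $\varphi_{e,u}P_u=\varphi_{e,v}P_v$ on every edge;
\item[(b)] for $s\leq2^{3\kappa/4}$, every $s$-sparse solution has the form $\mu_v=P_v\pi$ for a table $\pi$ on $X$ with $|\pi|\leq2s$.
\end{enumerate}
The model \emph{displays} a linear map $\varphi$ on $X$ if $\varphi=\varphi'P_v$ for some vertex $v$ and linear map $\varphi'$.
\end{definition}

Lemmas \ref{product} and \ref{cube} provide models, with one vertex for each table and one edge for each assumed equality. Two models of $X$ can be \emph{joined} if both display every member of a $(\kappa,1/4)$-lossless family. For each member, we add an edge which equates its two displayed images. The result is again a model, because the two tables $\pi$ have at most $4s\leq2^\kappa$ atoms in total and so coincide by the uniqueness property.

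\begin{lemma}\label{model}
Let $40\kappa<M\leq8N$, and let $\varphi_1,\ldots,\varphi_D$ be linear maps on $X=\F_2^M$ with at most $3\kappa+3$ output bits each. One can construct in polynomial time a model of $X$ of size at most $(D+1)M^{O(1)}$ which displays every $\varphi_i$ and has
\begin{enumerate}
\item[(i)] width at most $3M/4$; or,
\item[(ii)] if $M=\ell^3$ with $\ell\geq3\kappa+3$, width at most $(3\kappa+1)\ell^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $D\geq1$. Since $\kappa<M$, each family below has $M^{O(1)}$ members.

(i) Split $X=X'\times X''$ into halves of dimension at most $\lceil M/2\rceil$, and take $(\kappa,1/4)$-lossless families $\G$ and ${\cal H}$ on them. Write $\varphi_i(x',x'')=\varphi_i'x'+\varphi_i''x''$. For each $i$, apply Lemma \ref{product} to $\G$ and the family $\{(h,\varphi''_i)~|~h\in{\cal H}\}$. This gives a model of width at most $\lceil M/2\rceil+6\kappa+3\leq3M/4$. Its vertex maps $(x',x'')\mapsto(x',hx'',\varphi_i''x'')$ display $\varphi_i$. They also display the lossless family $(x',x'')\mapsto(x',hx'')$, which does not depend on $i$. Join the $D$ models in a path along this family.

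(ii) Take a $(\kappa,1/(200\ell^3))$-lossless family $\G$ on $\F_2^\ell$. A \emph{coordinate system} is a linear bijection $\theta$ from $X$ to $\F_2^{\ell\times\ell\times\ell}$. By Lemma \ref{inter}, the family ${\cal L}(\theta)=\{g^{(1)}\theta~|~g\in\G\}$ is $(\kappa,1/4)$-lossless. By \emph{slab} $j$ of an array we mean its entries with first index $j$.

Let ${\cal N}(\theta,j)$ be the model obtained from Lemma \ref{cube} in the coordinates $\theta$, after appending the $j$'th input bit to the output of every $g\in\G$. Its width is $(3\kappa+1)\ell^2$. Its vertex with $i=1$ and index $g$ records both $g^{(1)}\theta x$ and slab $j$ of $\theta x$. Hence it displays ${\cal L}(\theta)$ and every linear function of that slab. It also displays ${\cal L}(\theta')$ whenever $\theta'$ is obtained from $\theta$ by adding one entry of slab $j$ to some other entry.

Fix a coordinate system $\theta_0$. For each $i$, choose a coordinate system $\theta_i$ in which $\varphi_i$ depends only on slab $1$; this is possible since $3\kappa+3\leq\ell^2$. Gaussian elimination leads from $\theta_0$ to $\theta_i$ by $O(M^2)$ steps, each of which adds one entry to another. For a step $\theta\to\theta'$ that adds an entry of slab $j$, take a copy of ${\cal N}(\theta,j)$, and end the sequence with ${\cal N}(\theta_i,1)$. Consecutive models display a common family ${\cal L}(\theta')$, so we can join them. The result displays $\varphi_i$ and ${\cal L}(\theta_0)$. Finally, join these $D$ models in a path along ${\cal L}(\theta_0)$.
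\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sparse}, First part]
Consider a 3-CNF formula with $N$ variables and at most $N$ clauses; unused variables may be added to make $N$ large. We prove the following statement, in which $c_0\geq8$ is an integer that does not depend on $C$.

\emph{One can construct in polynomial time a network of size at most $N^{c_0}$ and width at most $40\kappa$ with two properties. If the formula is satisfiable, the network has a point solution. If it is not, the network has no $2^{\kappa/2}$-sparse solution of nonzero mass.}

Start with a single vertex whose space is $\F_2^N$, and take a $(\kappa,1/4)$-lossless family $\G$ on it. For each clause and each $g\in\G$, add a test whose map outputs $gx$ and the three variables of the clause. Forbid the values in which these three variables falsify the clause. A satisfying assignment gives a point solution. Conversely, suppose a nonzero table with at most $2^\kappa$ atoms passes the tests. By Eq.~(\ref{iso}), some $g$ isolates an atom $x$. The tests involving this $g$ then show that $x$ satisfies every clause.

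We now lower the width in rounds. Suppose the current bound on the width is $M>40\kappa$. A round has three steps.
\begin{enumerate}
\item Replace each edge $e=uv$ by parallel edges with maps $g\varphi_{e,u}$ and $g\varphi_{e,v}$, where $g$ runs over a $(\kappa,1/4)$-lossless family on $Y_e$. All edge and test maps now have at most $3\kappa+3$ output bits.
\item If $M>(16\kappa)^{12}$, pad each vertex space to dimension $\lceil M^{1/3}\rceil^3\leq8M$. Otherwise pad it to dimension $M$.
\item Replace each vertex by a model which displays all the edge and test maps at that vertex. Use Lemma \ref{model}(ii) in the first case of step 2, and Lemma \ref{model}(i) in the second. Move each edge end and each test to a vertex that displays its map, replacing $\varphi$ by the corresponding $\varphi'$.
\end{enumerate}
The new width is at most $16\kappa M^{2/3}\leq M^{3/4}$ in the first case, and at most $3M/4$ in the second. So it falls to at most $40\kappa$ after $R=O(\log\log N)$ rounds.

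A round multiplies the size by at most $M^c$, for an absolute constant $c$. The rounds of the first kind together contribute a factor of at most
\[
N^{c(1+3/4+(3/4)^2+\cdots)}=N^{4c}.
\]
There are $O(\log\kappa)$ rounds of the second kind, and they contribute $\kappa^{O(\log\kappa)}\leq N$. The initial size is at most $N^7$, so the size bound follows. The networks are described by binary matrices and clause patterns, so the construction takes polynomial time.

By property (a) of a model, a point solution before a round gives one after it. Conversely, take an $s$-sparse solution after a round, with $s\leq2^{3\kappa/4}$. By property (b), the tables in each model are the images of one table with at most $2s$ atoms and the same mass. These tables satisfy the tests and the edges created in step 1. By the uniqueness property they satisfy the original edges as well. We thus get a $2s$-sparse solution of the same mass before the round.

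Since $2^R\leq2^{\kappa/4}$ for large $N$, this argument applies to every round. A $2^{\kappa/2}$-sparse solution of nonzero mass for the final network therefore yields a nonzero table on $\F_2^N$ which has at most $2^{3\kappa/4}$ atoms and passes the initial tests. The formula is then satisfiable.
\end{proof}

\subsection{Widening the gap}

The first part already gives a polynomial gap. What matters for the second part is that the sparsity threshold $2^{C\lambda}$ can be made an arbitrarily large power of the number of vertices. We attach a register to every table and repeatedly hash the contents of one vertex into it. For an unsatisfiable formula, a greedy choice of vertex makes the number of atoms in the register grow much faster than the number of tables.

\begin{proof}[Proof of Theorem \ref{th:sparse}, Second part]
Fix an integer $t\geq4/\epsilon$, and apply the first part with $C=3t(c_0+1)$. Put
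\[
K=2^{C\lambda},\qquad w=40\kappa=80C\lambda.
\]
The network has $k\leq2^{c_0\lambda}$ vertices, and we pad each vertex space to $\F_2^w$. Let $Z=\F_2^{(t+2)w}$. Lemma \ref{guv} with $r=t$ gives a $(tw,1/4)$-lossless family ${\cal H}$ of maps from $Z\times\F_2^w$ to $Z$. Indeed, its size is polylogarithmic in $N$, hence at most $2^\lambda$ for large $N$, and its outputs need at most $(t+1)w+\lambda\leq(t+2)w$ bits.

A \emph{history} is a sequence of at most $160t$ pairs $(v,h)$, where $v$ is a vertex and $h\in{\cal H}$. For each history $\tau$ and each vertex $v$, we introduce a table $\mu_{\tau,v}$ on $Z\times\F_2^w$. The weights in these tables are the unknowns of our system. The equations say the following.
\begin{enumerate}
\item[(E1)] For each $\tau$ and each $z\in Z$, the tables $\mu_{\tau,v}(z,\cdot)$ form a solution of the network. We write $\rho_\tau(z)$ for their common mass, so that $\rho_\tau$ is a table on $Z$.
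\item[(E2)] For the empty history, $\rho_\emptyset$ has weight one at $z=0$ and weight zero elsewhere.
\item[(E3)] If $\tau'$ is $\tau$ followed by $(v,h)$, then $\rho_{\tau'}=h\mu_{\tau,v}$.
\end{enumerate}
Each condition equates a sum of unknowns with another such sum or with $0$ or $1$. So the coefficients lie in $\{0,1,-1\}$ and do not depend on $\F$.

The number of tables is at most
\[
2^{c_0\lambda}\sum_{j=0}^{160t}2^{(c_0+1)\lambda j}\ \leq\ 2^{(c_0+1)\lambda(160t+1)}\ \leq\ 2^w,
\]
and each has $2^{(t+3)w}$ entries. Add unused unknowns so that there are exactly $n=2^{(t+4)w}$. For fixed $\epsilon$, the whole system has size polynomial in $N$ and can be written down in polynomial time.

Suppose the formula is satisfiable, and let $(x_v)$ be the atoms of a point solution. Define $z_\emptyset=0$, and $z_{\tau'}=h(z_\tau,x_v)$ when $\tau'$ is $\tau$ followed by $(v,h)$. Give $\mu_{\tau,v}$ the single atom $(z_\tau,x_v)$, with weight one. This satisfies (E1)--(E3) and has at most $2^w\leq n^\epsilon$ nonzero entries, proving (i).

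Now suppose the formula is unsatisfiable, and assume for contradiction that the system has a solution in which every table has at most $2^{tw}$ atoms. Fix a history $\tau$. For each atom $z$ of $\rho_\tau$, the solution of the network in (E1) has nonzero mass. By the first part, $|\mu_{\tau,v}(z,\cdot)|>K$ for some $v$. Summing over $z$ and choosing the best vertex, we find $v$ with
\begin{equation}\label{grow}
|\mu_{\tau,v}|\ \geq\ \frac Kk\,|\rho_\tau|.
\end{equation}
If $\tau$ has length less than $160t$, then Eq.~(\ref{iso}) and (E3) give an $h$ for which the extension $\tau'$ of $\tau$ by $(v,h)$ satisfies
\[
|\rho_{\tau'}|\ \geq\ \frac{K}{2k}\,|\rho_\tau|\ \geq\ 2^{C\lambda/2}|\rho_\tau|.
\]
The last step uses $C\geq2(c_0+1)$. Starting from $|\rho_\emptyset|=1$ and extending $160t$ times, we reach a history with $|\rho_\tau|\geq2^{80C\lambda t}=2^{tw}$. As $K>k$, Eq.~(\ref{grow}) now produces a table with more than $2^{tw}$ atoms, a contradiction.

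Every solution therefore has more than $2^{tw}=n^{1-4/(t+4)}\geq n^{1-\epsilon}$ nonzero entries, proving (ii).
\end{proof}

We close this section with some corollaries. The first concerns the dual problem of sensor placement.

\begin{corollary}
Given $\dot x=Ax$ and a vector $c$, it is NP-hard to approximate within $n^{1-\epsilon}$, for any $\epsilon>0$, the least number of variables whose trajectories determine $c^Tx(0)$.
\end{corollary}

\begin{proof}
The variables in $S$ determine $c^Tx(0)$ exactly when $c\in{\rm span}\{(A^T)^k{\bf e}_i~|~i\in S,\ k\geq0\}$. Apply Theorem \ref{th:reach} with $c=x^*$.
\end{proof}

The result of \cite{JOPT} also allows an error in the final state. Ours extends to any prescribed absolute error, although only by making the target exponentially large.

\begin{corollary}\label{error}
For any positive integer $\eta$, which may be part of the input, Theorem \ref{th:reach} remains true if the system need only come within distance $\eta$ of the target.
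\end{corollary}

\begin{proof}
Let $\Delta$ be a common denominator of the entries of $A$ and $x^*$. Since $A$ is symmetric with eigenvalues in $\{-1,-2\}$, the space ${\cal R}(S)$ has a basis among the integer vectors $\Delta{\bf e}_i$ and $\Delta A{\bf e}_i$, $i\in S$. These have norm at most $2\Delta$. The squared distance from $\Delta x^*$ to ${\cal R}(S)$ is a ratio of integer Gram determinants, so by Hadamard's inequality it is zero or at least $(2\Delta)^{-2n}$. After multiplying $x^*$ by $2\eta\Delta(2\Delta)^n$, which has polynomially many bits, coming within $\eta$ of the target is the same as reaching it.
\end{proof}

Theorem \ref{th:sparse} also applies to the other problems studied in \cite{ABSS}. For finite fields and lattices, where polynomial factors were first obtained in \cite{OAI}, we record the consequences without claiming priority.

\begin{corollary}
For every $\epsilon>0$, it is NP-hard to approximate within $n^{1-\epsilon}$ the least number of violated equations in a system of $n$ linear equations, over $\R$ or over any fixed finite field. It is also NP-hard to approximate the Euclidean closest vector problem in dimension $n$ within $n^{1/2-\epsilon}$.
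\end{corollary}

\begin{proof}
Take the system of Theorem \ref{th:sparse}. We can decide in polynomial time whether it is solvable over the field in question, or over $\mathbb Z$. If it is not, the formula is unsatisfiable. Otherwise write its solutions as $x_0-Wy$. The nonzero entries of this vector correspond to the violated equations of $Wy=x_0$, which gives the first statement. Over $\mathbb Z$, the distance from $x_0$ to the lattice generated by the columns of $W$ is at most $n^{\epsilon/2}$ in case (i) and exceeds $n^{(1-\epsilon)/2}$ in case (ii).
\end{proof}

\section{Approximating minimal reachability}\label{sec:alg}

We now show that a factor slightly below $n$ is achievable for every $A$. The argument is the usual partitioning method (see \cite{Hal}), and uses only that ${\cal R}(S)$ grows with $S$. The algorithm is as follows.

\begin{enumerate}
\item Partition $\{1,\ldots,n\}$ into at most $\lceil\log n\rceil$ groups, each of size at most $\lceil n/\log n\rceil$.
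\item For every union $S$ of groups, test whether $x^*\in{\cal R}(S)$.
\item Output the smallest union that passes.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{th:alg}]
There are at most $2n$ unions. Each test is a rank computation with the vectors $x^*$ and $A^k{\bf e}_i$, where $k<n$ and $i\in S$, and so takes polynomial time. An optimal set meets at most $\mr(A,x^*)$ groups. The union of these groups passes the test and has at most $\lceil n/\log n\rceil\,\mr(A,x^*)$ elements.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that minimal reachability, like the sparsest solution of a real linear system, is NP-hard to approximate within $n^{1-\epsilon}$, while a factor of $O(n/\log n)$ is achievable. Up to the arbitrarily small $\epsilon$, this settles its approximability. Reaching a single state is therefore far harder to optimize than making the whole system controllable, for which a logarithmic factor is possible \cite{O}.

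Several questions remain. Corollary \ref{error} tolerates only an exponentially small error relative to $\|x^*\|$, and we do not know whether the factor $n^{1-\epsilon}$ persists when the relative error is inverse-polynomial. Our matrices also have eigenvalues of large multiplicity, whereas for a symmetric matrix with distinct eigenvalues Lemma \ref{pbh} gives an ordinary hitting set problem. It would be interesting to know how the best approximation factor grows with the multiplicity.

\end{document}
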